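\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\bC{\mathbb C}\def\bD{\mathbb D}\def\bQ{\mathbb Q}\def\bR{\mathbb R}\def\bZ{\mathbb Z}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cG{\mathcal G}\def\cP{\mathcal P}\def\cR{\mathcal R}\def\cS{\mathcal S}
\def\fk{\mathfrak k}\def\fn{\mathfrak n}\def\fs{\mathfrak s}\def\fv{\mathfrak v}
\def\fz{\mathfrak z}\def\fS{\mathfrak S}
\def\al{\alpha}\def\la{\lambda}\def\ph{\varphi}\def\de{\partial}
\def\lan{\langle}\def\ran{\rangle}\def\inv{^{-1}}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Schwartz extensions via equivariant functions]
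{Schwartz extensions of spherical transforms\\ on nilpotent Gelfand pairs\\ via equivariant functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A nilpotent Gelfand pair $(N,K)$ has \emph{property (S)} if its spherical transform identifies the $K$-invariant Schwartz functions on $N$ with the restrictions of Schwartz functions to the Gelfand spectrum, embedded in $\bR^d$. A theorem of Fischer, Ricci and Yakimova gives (S) under two hypotheses: that the quotient pairs of $(N,K)$ have it, and that a formula of Hadamard type holds.

We give a short proof of this theorem, by induction on a statement about vector-valued $K$-equivariant functions. The proof uses neither hypothesis and no classification. It therefore shows that every nilpotent Gelfand pair has property (S).
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Presentation}

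The Fourier transform is an automorphism of the Schwartz space of $\bR^n$. This paper is about the corresponding statement for the spherical transform of a nilpotent Gelfand pair.

Such a pair consists of a connected, simply connected nilpotent Lie group $N$ and a compact Lie group $K$ acting on it by automorphisms, in such a way that $K$-invariant integrable functions commute under convolution. Choose symmetric generators $\cD=(D_1,\dots,D_d)$ of the algebra $\bD(N)^K$ of left- and $K$-invariant differential operators. Listing the eigenvalues of each bounded spherical function realises the Gelfand spectrum as a closed set $\Sigma_\cD\subset\bR^d$ \cite{FeRu}. Let $\cS(\Sigma_\cD)$ be the space of restrictions to $\Sigma_\cD$ of Schwartz functions, with the quotient topology. The property in question is
\begin{center}
(S)\quad \emph{the spherical transform is an isomorphism of $\cS(N)^K$ onto $\cS(\Sigma_\cD)$.}
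\end{center}

The main theorem of Fischer, Ricci and Yakimova \cite[Theorem 6.6]{FRY} asserts (S) under two assumptions:
\begin{enumerate}
\item[(i)] the quotient pairs attached to the non-trivial $K$-orbits in $[\fn,\fn]$ satisfy (S);
\item[(ii)] an expansion formula of Hadamard type, called hypothesis (H), is valid.
\end{enumerate}
Our Theorem \ref{thm_main} reaches the same conclusion, with a shorter proof, for every nilpotent Gelfand pair.

The simplification comes from changing the statement on which one inducts. The Taylor coefficients of an invariant function are equivariant but usually not invariant. Property (S) does not directly apply to them, and this is why (ii) is assumed in \cite{FRY}. We work instead with the following \emph{property (E)}:
\begin{quote}
every $K$-equivariant Schwartz function from $N$ to a finite-dimensional $K$-module is a finite sum $\sum E_jF_j$, where the $E_j$ are equivariant left-invariant differential operators and the $F_j$ are invariant functions with spherical transform in $\cS(\Sigma_\cD)$.
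\end{quote}
For the trivial module this is (S). It is proved in three steps.
\begin{enumerate}
\item If a central quotient of $N$ has (E), we can remove a whole Taylor series in the corresponding central frequencies. The remainder is divisible by a function vanishing to infinite order.
\item If $K$ acts non-trivially on the centre, the remainder is handled by finitely many quotient pairs. The flat factor absorbs the singularities of the changes of variables.
\item If $K$ acts trivially on the centre, the remainder is handled on a fixed Fock space. The estimate needed there holds because the non-zero eigenvalues of a positive semidefinite integer matrix have product at least $1$.
\end{enumerate}

\subsection{Earlier work on property (S)}

For abelian $N$, property (S) is derived in \cite{ADR2} from G.~Schwarz's theorem on smooth invariants \cite{Schw}. Astengo, Di Blasio and Ricci proved it for Heisenberg groups \cite{ADR1,ADR2}. Pairs whose orbits in the centre are spheres are treated in \cite{FR,FRY1}, and pairs in Vinberg's list in \cite{FRY3,FRY}. The general statement is recorded as a conjecture in \cite{FRY3,ADR3}, and we know of no earlier proof of it.

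Much of our outline comes from these works. Splitting a function into a Taylor series and a flat remainder is the method of \cite{ADR1,ADR2}, which builds on Geller's expansion \cite{Ge}. Quotient pairs and their use with slices are due to Fischer, Ricci and Yakimova \cite{FRY3,FRY}, and an induction of the same shape underlies \cite{Schw}. Writing equivariant functions as equivariant operators applied to invariant functions is an idea of \cite{FRY2}, where it is carried out for the cases arising from Vinberg's list. Generators with integer eigenvalues on Fock space are used in \cite{ADR2}, where they come from a rationality theorem \cite{BR} proved by classification.

What we add is the use of (E) as the inductive statement, the use of a flat factor to transfer extensions, and the estimate in Lemma \ref{lem_fock}(ii). These make several parts of \cite{FRY} unnecessary. We do not parametrise the spherical functions, identify open parts of two spectra, extend the symmetrisation to non-polynomial symbols, or prove $L^2$ inequalities between the generators. Nor do we sum infinitely many rescaled local extensions.

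When $K$ acts trivially on $[\fn,\fn]$, assumptions (i) and (ii) are void. The theorem of \cite{FRY} then reduces to Proposition 2.7 of that paper, which is stated without proof, with a reference to the method of \cite{ADR1}. Our argument includes this case. No result of \cite{FRY} is used.

\subsection{Plan of the paper}

Section \ref{sec_gen} contains the notation, the standard facts we need and the definition of (E). Steps (1), (2) and (3) occupy Sections \ref{sec_central}, \ref{sec_quotient} and \ref{sec_trivial}, which are independent of each other. They are combined in Section \ref{sec_main}.

\section{Generalities on nilpotent Gelfand pairs and property (E)}\label{sec_gen}

\subsection{Definitions and notation}

The action of $K$ need not be faithful. The pair $(N,K)$ is a nilpotent Gelfand pair if and only if $\bD(N)^K$ is commutative \cite{W}, and then $N$ has step at most two \cite{BJR}. We identify $N$ with $\fn$ by the exponential map, fix a $K$-invariant inner product, and take the orthogonal decompositions
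$$
\fn=\fv\oplus\fz,\qquad \fz=\fz_0\oplus\check\fz .
$$
Here $\fz$ is the centre and $\check\fz$ is its subspace of $K$-fixed vectors. (In \cite{FRY} the splitting is along $[\fn,\fn]$. It matters in Section \ref{sec_trivial} that we use the whole centre.)

Throughout, $W$ is a finite-dimensional unitary $K$-module, and
$$
\cS_W=\big(\cS(N)\otimes W\big)^K,\qquad \bD_W=\big(\bD(N)\otimes W\big)^K .
$$
Operators in $\bD_W$ map $\cS(N)^K$ to $\cS_W$. On a Euclidean space we use the Schwartz norms $\|f\|_n=\sup_{x,\,|\al|\le n}(1+|x|)^n|\de^\al f(x)|$. If $a$ is a smooth function on $\fz$ with polynomially bounded derivatives, $M_a$ is the operator which multiplies the partial Fourier transform $\int_\fz F(v,z)e^{-i\lan\zeta,z\ran}dz$ by $a(\zeta)$. It commutes with $\bD(N)$.

\subsection{Symmetrisation and quotients}\label{subsec_sym}

Let $\fS(\fn)$ be the complexified symmetric algebra. The symmetrisation $\la:\fS(\fn)\to\bD(N)$ is a $K$-equivariant, $\fS(\fz)$-linear bijection, and $\la(pq)-\la(p)\la(q)$ has order less than $\deg p+\deg q$. By Hilbert's finiteness theorem, for any finite-dimensional $K$-module $V$ the algebra $\fS(V)^K$ and its module $(\fS(V)\otimes W)^K$ are finitely generated. By induction on the order, so are the algebra $\bD(N)^K$ and its right module $\bD_W$. A \emph{generating system} is any finite tuple of symmetric generators of $\bD(N)^K$, redundant or not.

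We identify $Z\in\fz$ with the function $i\lan\zeta,Z\ran$ of $\zeta\in\fz$. A real polynomial $q$ on $\fz$ thus becomes the symmetric central operator $M_q$. Through $\la\inv$, each $E\in\bD(N)\otimes W$ becomes a polynomial map
$$
\fz\ni\zeta\longmapsto E(\zeta)\in\fS(\fv)\otimes W,
$$
which is equivariant exactly when $E\in\bD_W$. For fixed $\zeta$, the $E\in\bD(N)$ with $E(\zeta)=0$ form the two-sided ideal generated by the elements $Z-i\lan\zeta,Z\ran$.

For a subspace $\fs\subset\fz$ let $N'=N/\exp\fs$, with Lie algebra identified with $\fv\oplus(\fz\cap\fs^\perp)$. We write $\cR$ both for integration over $\fs$, from $\cS(N)$ to $\cS(N')$, and for the quotient map $\bD(N)\to\bD(N')$. Then $\cR(EF)=(\cR E)(\cR F)$. We regard operators on $N'$ as polynomial maps on $\fz\cap\fs^\perp$, so that $\cR E$ is the restriction of $E$.

\subsection{Spherical transform and representations}

The spherical transform of $F\in L^1(N)^K$ is $\cG F(\xi)=\int_NF(x)\ph_\xi(x\inv)\,dx$, where $\ph_\xi$ is the bounded spherical function with eigenvalues $\xi\in\Sigma_\cD$. It is injective. The known half of (S) is the following consequence of Hulanicki's theorem \cite{Hu}. See \cite{ADR2,FR}, or \cite[Sections 4 and 5]{ADR3} for this formulation.

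\begin{theorem}\label{thm_hul}
For every generating system $\cD$ there is a continuous linear map $T:\cS(\bR^d)\to\cS(N)^K$ with $\cG(Tm)=m|_{\Sigma_\cD}$. Its range does not depend on $\cD$.
\end{theorem}

For an irreducible unitary representation $\pi$ of $N$, let $e^{i\lan\zeta_\pi,\cdot\ran}$ be its central character, and put $\pi(F)=\int_N\pi(x)\inv\otimes F(x)\,dx$. The operators $\pi(F)$ determine $F$, and
$$
\pi(EF)=d\pi(E)\pi(F),\qquad \pi(M_aF)=a(\zeta_\pi)\pi(F).
$$
The operator $d\pi(E)$ depends only on $E(\zeta_\pi)$. The irreducible representations of $N'$ are those with $\zeta_\pi\perp\fs$, and for them $\pi(\cR F)=\pi(F)$ and $d\pi(\cR E)=d\pi(E)$.

\begin{lemma}\label{lem_pi}
The space of $\pi$ has an orthonormal basis of smooth joint eigenvectors of $d\pi(\cD)$. If $e$ is any smooth joint eigenvector, with eigenvalues $\xi$, then
\begin{equation}\label{eq_pi}
\pi(E\,Tm)\,e=m(\xi)\,d\pi(E)\,e\qquad\big(E\in\bD(N)\otimes W,\ m\in\cS(\bR^d)\big).
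\end{equation}
\end{lemma}

\begin{proof}
Let $\Delta\in\bD(N)^K$ be the sum of the squares of an orthonormal basis of $\fn$. By the Stone--von Neumann theorem, $-d\pi(\Delta)$ is a harmonic oscillator plus a constant, or $\pi$ is one-dimensional. Its eigenspaces are therefore finite-dimensional, consist of smooth vectors and span a dense subspace. The commuting symmetric operators $d\pi(D_j)$ can be diagonalised on each of them.

For any vector $e'$, the function $u(x)=\int_K\lan\pi(kx)e,e'\ran\,dk$ is a bounded $K$-invariant joint eigenfunction with eigenvalues $\xi$. Such a function is determined by its value at the identity \cite[Ch.~IV, \S2]{He}. So $\xi\in\Sigma_\cD$ and $u=\lan e,e'\ran\ph_\xi$. Hence $\pi(F)e=\cG F(\xi)e$ for invariant $F$, which gives \eqref{eq_pi}.
\end{proof}

\subsection{Property (E)}\label{subsec_E}

\begin{definition}
Let $\cE_W\subset\cS_W$ be the linear span of the functions $E\,Tm$ with $E\in\bD_W$ and $m\in\cS(\bR^d)$. The pair $(N,K)$ has {\rm property (E)} if $\cE_W=\cS_W$ for every $W$.
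\end{definition}

The space $\cE_W$ does not depend on $\cD$. By \eqref{eq_pi} we have $D_jTm=T(\xi_jm)$, so for the trivial module $\cE_W$ is the range of $T$. If (E) holds, $T$ induces a continuous bijection $\cS(\Sigma_\cD)\to\cS(N)^K$ inverse to $\cG$. By the open mapping theorem, \emph{(E) implies (S)}.

We call $a\in C^\infty(\bR)$ a \emph{flat cutoff} if $a=0$ on $(-\infty,0]$ and $a=1$ near $+\infty$. Any real $K$-invariant polynomial $q$ on $\fz$ can be taken as $D_1$, and then \eqref{eq_pi} gives $M_{a\circ q}Tm=T(a(\xi_1)m)$. Hence
\begin{equation}\label{eq_stable}
M_{a\circ q}\,\cE_W\subset\cE_W .
\end{equation}

\subsection{Tempered and rapid functions}

Let $h$ be a real polynomial on a Euclidean space, $\Omega$ a union of components of $\{h\ne0\}$, and $w(\xi)=1+|\xi|+|h(\xi)|\inv$. A smooth function on $\Omega$ is \emph{tempered} if each of its derivatives is $O(w^n)$ for some $n$. It is \emph{rapid} if each derivative is $O(w^{-n})$ for all $n$. Derivatives of order zero are included.

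The product of a tempered and a rapid function is rapid. Since $h$ vanishes on $\de\Omega$, a rapid function extended by zero is a Schwartz function, and we always extend it in this way. The Leibniz rule and the inequality $w\le(1+|\xi|)(1+|h|\inv)$ give the following.

\begin{lemma}\label{lem_rapid}
Suppose that each derivative of $b$ is $O(|h|^n)$ for all $n\ge0$, and that each derivative of $u$ is $O\big(w^{n_0}(1+|\xi|)^{-n}\big)$ for some $n_0$ and all $n$. Then $bu$ is rapid.
\end{lemma}

\section{Central reductions and Taylor series}\label{sec_central}

In this section $\fs\ne\{0\}$ is a $K$-invariant subspace of $\fz$, $N'=N/\exp\fs$, and $\sigma$ is the $\fs$-component of $\zeta$. Averaging over $K$ shows that $\cR$ maps $\bD(N)^K$ onto $\bD(N')^K$, so $(N',K)$ is a nilpotent Gelfand pair. We prove the following.

\begin{proposition}\label{prop_central}
Assume that $(N',K)$ has property (E). For every $F\in\cS_W$ there are a flat cutoff $a$ and $G\in\cS_W$ such that
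$$
F-M_{a(|\sigma|^2)}G\in\cE_W .
$$
\end{proposition}

Let $\widehat F(x,\sigma)$, with $x\in\fs^\perp$, be the Fourier transform in the $\fs$-variables, so that $\widehat F(\cdot,0)=\cR F$. Let $\cS_W^k$ be the closed subspace of $\cS_W$ on which the $\sigma$-derivatives of $\widehat F$ of order less than $k$ vanish at $\sigma=0$. Put $\bD_W^k=(\fs^k\bD(N)\otimes W)^K$. These operators map $\cS(N)^K$ into $\cS^k_W$.

\subsection{Choice of generators}

Take generators $\rho_1,\dots,\rho_d$ of $\fS(\fn)^K$ and finitely many generators $e_j$ of the module $(\fS(\fn)\otimes W)^K$, all homogeneous separately in $\fs$ and in $\fs^\perp$. We take each $\rho_i$ real up to a power of $\sqrt{-1}$, in such a way that $D_i=\la(\rho_i)$ is symmetric, and we set $E_j=\la(e_j)$. Let $c\ge1$ bound the $\fs$-degrees of all these generators. Let $\xi'$ be the group of coordinates $\xi_i$ for which $\rho_i$ has positive $\fs$-degree.

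\begin{lemma}\label{lem_gen}
The space $\bD_W^k$ is spanned by operators $E_jD^\al\in\bD_W^k$ for which $\xi^\al$ has degree at least $k/c-1$ in $\xi'$.
\end{lemma}

\begin{proof}
As $\la$ is $\fS(\fs)$-linear, an element of $\bD_W^k$ is $\la(p)$ with $p\in(\fs^k\fS(\fn)\otimes W)^K$. By homogeneity, $p$ is a combination of terms $e_j\rho^\al$ of $\fs$-degree at least $k$ and total degree at most $\deg p$. The corresponding $E_jD^\al$ are as stated. Subtracting the same combination of them from $\la(p)$ leaves an element of $\bD_W^k$ of lower order, and we conclude by induction.
\end{proof}

\subsection{Factorisation of flat functions}

The next lemma is a Schwartz version of a classical one, cf.\ \cite[Ch.~V]{To}.

\begin{lemma}\label{lem_factor}
If $F\in\bigcap_k\cS_W^k$, then $F=M_{a(|\sigma|^2)}G$ for some flat cutoff $a$ and some $G\in\cS_W$.
\end{lemma}

\begin{proof}
Take a smooth $\phi\ge0$, supported in $(\frac12,2)$, with $\sum_{j\in\bZ}\phi(2^ju)=1$ for $u>0$. Put $\phi_j=\phi(2^j\,\cdot)$ for $j\ge1$ and $\phi_0=\sum_{j\le0}\phi(2^j\,\cdot)$. By Taylor's formula, every Schwartz norm of $f_j=\phi_j(|\sigma|^2)\widehat F$ is $O(2^{-jn})$ for all $n$. So there is a non-decreasing sequence of integers $0\le n_j\to\infty$ with
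$$
\|f_j\|_{n_{j+1}}\le2^{-jn_{j+1}^2}\qquad\text{for large }j .
$$
The function $a=\sum_{j\ge0}2^{-jn_j}\phi_j$ is a flat cutoff, and $a\ge2^{-(j+1)n_{j+1}}$ on the support of $\phi_j$. Since $a(|\sigma|^2)$ has bounded derivatives,
$$
\big\|f_j/a(|\sigma|^2)\big\|_n\le C_n\,2^{(n+1)(j+1)n_{j+1}}\|f_j\|_n .
$$
This is summable in $j$ for every $n$. So $\widehat G=\sum_jf_j/a(|\sigma|^2)$ defines the required $G$.
\end{proof}

\subsection{Proof of Proposition \ref{prop_central}}

Let $T'$ be the map of Theorem \ref{thm_hul} for the generating system $\cR\cD$ of $(N',K)$. By Lemma \ref{lem_pi}, $\cR Tm=T'm$.

Suppose first that $F\in\cS_W^k$. The term of degree $k$ in the Taylor series of $\widehat F$ at $\sigma=0$ lies in $(\cS(N')\otimes\cP^k(\fs)\otimes W)^K$, where $\cP^k(\fs)$ is the module of homogeneous polynomials of degree $k$. By (E) for $(N',K)$, it is a finite sum of terms $E'\,T'm$. Lift each $E'$ to a $K$-invariant element $\sum_{|\gamma|=k}\sigma^\gamma\otimes A_\gamma$, with $A_\gamma\in\bD(N)\otimes W$. Reading $\sigma^\gamma$ as a central operator, we get $E=\sum\sigma^\gamma A_\gamma\in\bD_W^k$. The Fourier transform of $E\,Tm$ has leading Taylor term
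$$
\sum_\gamma\sigma^\gamma\,\cR(A_\gamma Tm)=E'\,T'm .
$$
Subtracting these functions $E\,Tm$ from $F$ therefore leaves an element of $\cS_W^{k+1}$.

Now let $F\in\cS_W=\cS_W^0$. Iteration gives finite sums
$$
F_k=\sum_{j,\al}E_jD^\al\,Tm_{kj\al},\qquad\text{with}\quad F-\sum_{k<n}F_k\in\cS_W^n\quad\text{for all }n,
$$
where only the operators of Lemma \ref{lem_gen} occur in $F_k$. We sum this series by Borel's method. Let $\chi_k(\xi)=\chi(\xi'/\varepsilon_k)$, with $\chi\in C_c^\infty$ equal to $1$ near $0$, and set
$$
m_{kj}=\chi_k\sum_\al\xi^\al m_{kj\al},\qquad
\tilde F_k=\sum_jE_j\,Tm_{kj}=\sum_{j,\al}E_jD^\al\,T(\chi_km_{kj\al})\in\cS_W^k .
$$
For $n<k/c-1$, the norm $\|m_{kj}\|_n$ tends to $0$ with $\varepsilon_k$. Choose $\varepsilon_k$ so that all these norms are at most $2^{-k}$. Then $m_j=\sum_km_{kj}$ converges in $\cS(\bR^d)$, and
$$
\tilde F=\sum_k\tilde F_k=\sum_jE_j\,Tm_j\in\cE_W .
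$$
The function $(1-\chi_k)m_{kj\al}$ is divisible in $\cS(\bR^d)$ by every power of $|\xi'|^2$, and the operators $D_i$ corresponding to $\xi'$ lie in $\fs\bD(N)$. So $F_k-\tilde F_k\in\cS_W^n$ for all $n$. Hence, for all $n$,
$$
F-\tilde F=\Big(F-\sum_{k<n}F_k\Big)+\sum_{k<n}(F_k-\tilde F_k)-\sum_{k\ge n}\tilde F_k\in\cS_W^n .
$$
Lemma \ref{lem_factor}, applied to $F-\tilde F$, ends the proof.\qed

\section{Quotient pairs and slices}\label{sec_quotient}

In this section $\fz_0\ne\{0\}$, and $\zeta_0$ is the $\fz_0$-component of $\zeta$. For a unit vector $t\in\fz_0$, let $K_t$ be its stabiliser, and put
$$
N_t=N/\exp(\fk\cdot t),\qquad \fz_t=\fz\cap(\fk\cdot t)^\perp=(\fz_t\cap\fz_0)\oplus\check\fz .
$$
Note that $t\in\fz_t$ and $K_t\ne K$. As in \cite{FRY}, we call $(N_t,K_t)$ a \emph{quotient pair}.

\begin{proposition}\label{prop_quotient}
The quotient pairs are nilpotent Gelfand pairs. If they all have property (E), then $M_{a(|\zeta_0|^2)}\cS_W\subset\cE_W$ for every flat cutoff $a$.
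\end{proposition}

\subsection{Extension of operators from a slice}

Let $q=(q_1,\dots,q_l)$ be real homogeneous generators of the invariant polynomials on $\fz_0$, of degrees $\nu_i$, with $q_1=|\zeta_0|^2$. We use two classical theorems.

The \emph{slice theorem} \cite[Ch.~II, \S5]{Br} says that, for a small open ball $B$ about $t$ in $\fz_t\cap\fz_0$, the map $K\times_{K_t}B\to\fz_0$ is a diffeomorphism onto an open set. Fix a smaller concentric open ball $B_t$. Using a radial cutoff, we see that any smooth $K_t$-equivariant map from $B$ to a $K$-module agrees on $B_t$ with a smooth $K$-equivariant map on $\fz_0$.

\emph{Schwarz's theorem} \cite{Schw} says that every smooth invariant function on $\fz_0$ is $f\circ q$ with $f$ smooth. Its equivariant form \cite{Po} says that a smooth equivariant map $u$ from $\fz_0$ to a finite-dimensional $K$-module $W'$ is a finite sum $\sum(f_i\circ q)\,p_i$, where the $p_i$ are homogeneous equivariant polynomial maps. (Apply the first statement to ${\rm Re}\lan u(\zeta_0),y\ran$ on $\fz_0\oplus W'$ and differentiate in $y$ at $0$.)

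Choose $\cD$ beginning with $q_1,\dots,q_l$. Take $h=\xi_1$ and $\Omega=\{\xi_1>0\}\subset\bR^d$. Let $\cB$ be the linear span of the functions
\begin{equation}\label{eq_B}
\xi_1^{k/2}f\big(\xi_1^{-\nu_1/2}\xi_1,\dots,\xi_1^{-\nu_l/2}\xi_l\big),\qquad k\in\bZ,\ f\in C_c^\infty(\bR^l).
\end{equation}
They are tempered on $\Omega$ and depend only on $\xi_1,\dots,\xi_l$. The value of \eqref{eq_B} at $q(\zeta_0)$ is $|\zeta_0|^kf\big(q(\zeta_0/|\zeta_0|)\big)$. Finally, consider the open cone in $\fz_t$
$$
C_t=\{\zeta\in\fz_t:\ \zeta_0\ne0,\ \zeta_0/|\zeta_0|\in B_t\}.
$$

\begin{lemma}\label{lem_slice}
For each $E'\in(\bD(N_t)\otimes W)^{K_t}$ there are finitely many $E_i\in\bD_W$ and $\beta_i\in\cB$ such that
$$
E'(\zeta)=\sum_i\beta_i\big(q(\zeta_0)\big)E_i(\zeta)\qquad(\zeta\in C_t).
$$
\end{lemma}

\begin{proof}
Polynomials on $\check\fz$ are $K$-invariant and can be absorbed in the $E_i$. So we may assume that $E'$ depends only on $\zeta_0$ and is homogeneous, say of degree $k$. Its values lie in a finite-dimensional $K$-submodule of $\fS(\fv)\otimes W$. By the two theorems above, $E'=\sum(f_i\circ q)E_i$ on $B_t$, where $f_i\in C_c^\infty(\bR^l)$ and $E_i\in\bD_W$ is a homogeneous polynomial in $\zeta_0$, of degree $k_i$. By homogeneity, on $C_t$,
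\[
E'(\zeta)=\sum_i|\zeta_0|^{k-k_i}f_i\big(q(\zeta_0/|\zeta_0|)\big)E_i(\zeta).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop_quotient}}

By Lemma \ref{lem_slice}, at any given $\zeta\in C_t$ two operators in $\bD(N_t)^{K_t}$ agree with elements of the commutative algebra $\cR(\bD(N)^K)$. Their commutator is thus a polynomial map vanishing on $C_t$, hence zero. This proves the first assertion.

Finitely many of the sets $KB_t$ cover the unit sphere of $\fz_0$. Apply Schwarz's theorem to a subordinate invariant partition of unity. We get functions $\chi_t\in\cB$ such that, for $\zeta_0\ne0$, the numbers $\chi_t(q(\zeta_0))$ have sum $1$ and vanish unless $\zeta\in KC_t$. Given $G\in\cS_W$, it is enough to find, for each of these $t$, a function $F_t\in\cE_W$ such that, for all $\pi$,
\begin{equation}\label{eq_Ft}
\pi(F_t)=a(|\zeta_0|^2)\,\chi_t\big(q(\zeta_0)\big)\,\pi(G),\qquad\zeta=\zeta_\pi ,
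\end{equation}
the right-hand side being $0$ if $\zeta_0=0$. Indeed, then $M_{a(|\zeta_0|^2)}G=\sum_tF_t$.

Fix $t$ and enlarge $\cR\cD$ to a generating system $\cD_t=(\cR\cD,\cD')$ of $(N_t,K_t)$, with associated map $T_t$. Apply Lemma \ref{lem_slice} to the members of $\cD'$, and write the resulting elements of $\bD(N)^K$ as polynomials in $\cD$. This gives a tempered map $\Psi$ on $\Omega$ such that, whenever $\zeta_\pi\in C_t$, every joint eigenvalue of $d\pi(\cD_t)$ has the form $(\xi,\Psi(\xi))$. Eigenvalues are real, so we may replace $\Psi$ by its real part.

By (E) for the quotient pair, $\cR G=\sum_jE'_j\,T_tm_j$, a finite sum. Write $E'_j=\sum_i(\beta_{ij}\circ q)E_{ij}$ on $C_t$ by Lemma \ref{lem_slice}, and define
$$
m_{ij}(\xi)=a(\xi_1)\,\chi_t(\xi)\,\beta_{ij}(\xi)\,m_j\big(\xi,\Psi(\xi)\big),\qquad F_t=\sum_{i,j}E_{ij}\,Tm_{ij}.
$$
By the chain rule and Lemma \ref{lem_rapid}, the $m_{ij}$ are rapid. So $F_t\in\cE_W$.

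If $\zeta_\pi\in C_t$, then $\pi(G)=\pi(\cR G)$. Formula \eqref{eq_pi}, used for both pairs, shows that the two sides of \eqref{eq_Ft} agree on a basis of joint eigenvectors of $d\pi(\cD_t)$. The identity extends to $\zeta_\pi\in KC_t$, because $(\pi\circ k\inv)(F)=(1\otimes k)\pi(F)$ for $F\in\cS_W$. For all other $\pi$, both sides vanish.\qed

\section{Pairs with trivial action on the centre}\label{sec_trivial}

This section needs no inductive hypothesis.

\begin{proposition}\label{prop_trivial}
Assume that $K$ acts trivially on $\fz$. There are non-zero linear forms $\ell_1,\dots,\ell_r$ on $\fz$, with $r\ge0$, such that $M_b\cS_W\subset\cE_W$ whenever $b=\prod_ia_i(\ell_i^2)$ with flat cutoffs $a_i$.
\end{proposition}

We first solve the problem in a single Fock space. We then show that, away from finitely many hyperplanes, the dependence on $\zeta$ is a tempered change of variables.

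\subsection{An estimate on Fock space}

Let $K$ act unitarily on $\bC^n$. Let $\cP=\bC[z_1,\dots,z_n]$ carry the Fock inner product, for which $z_j^*=\de_j$, and let $\cA$ be the Weyl algebra generated by the $z_j$ and $\de_j$. As in Section \ref{subsec_sym}, the algebra $\cA^K$ and its right modules $(\cA\otimes W)^K$ are finitely generated.

An element of $\cA$ can be prescribed arbitrarily on a finite-dimensional subspace $V\subset\cP$. By averaging, if $V$ is stable under a closed subgroup $H\subset K$, then
\begin{equation}\label{eq_dense}
\text{the restriction map }(\cA\otimes W)^H\to\Hom_H(V,\cP\otimes W)\text{ is onto.}
\end{equation}
Assume that $\cA^K$ is commutative. By \eqref{eq_dense}, $\Hom_K(V,V)$ is commutative for every $K$-stable $V$. So $\cP=\bigoplus_\mu V_\mu$, with pairwise inequivalent irreducible $K$-modules $V_\mu$. The algebra $\cA^K$ acts on each $V_\mu$ by a character, and these characters are distinct, again by \eqref{eq_dense}.

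\begin{lemma}\label{lem_fock}
\begin{enumerate}
\item[\rm(i)] The algebra $\cA^K$ has generators $C_1,\dots,C_p$ whose joint eigenvalues $\eta_\mu$ on the $V_\mu$ are distinct points of $\bZ^p$.
\item[\rm(ii)] There are $A_1,\dots,A_s\in(\cA\otimes W)^K$ and linear forms $c_{j\mu}$ on $\Hom_K(V_\mu,\cP\otimes W)$ such that
$$
X=\sum_jc_{j\mu}(X)\,A_j|_{V_\mu},\qquad|c_{j\mu}(X)|\le C(1+|\eta_\mu|)^L\|X\|
$$
for all $X$. Here $\|X\|$ is the operator norm, and $C$, $L$ do not depend on $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H$ be the identity component of $K$, and $\kappa$ its index. Then $\cP$ is also multiplicity free under $H$, cf.\ \cite{BJLR}. Indeed, by Frobenius reciprocity, the multiplicity of an $H$-type in $\cP$ is at most the length of the $K$-module it induces, hence at most $\kappa$. But two independent highest weight vectors $f,g$ of equal weight would give $\kappa+1$ independent ones of equal weight, namely the $f^ig^{\kappa-i}$.

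Next we choose rational coordinates. Fix a maximal torus of $H$ and Chevalley root vectors with $X_\al^*=X_{-\al}$. Let $\fk_\bQ$ be the rational form of $\fk_\bC$ spanned by the $X_\al$ and by the Cartan elements on which all weights are rational. In a unitary $H$-module, an orthonormal basis of the highest weight vectors generates under $\fk_\bQ$ a rational form on which the inner product is rational. Take orthogonal bases of these forms in $W$ and in the space of linear polynomials. In the new coordinates, $\fk_\bQ$ acts by rational matrices and $z_j^*\in\bQ\,\de_j$. This has two consequences.
\begin{itemize}
\item The spaces $\cA^H$ and $(\cA\otimes W)^H$ are spanned by operators with rational coefficients. If $B,B'\in(\cA\otimes W)^H$ have rational coefficients, so has $B^*B'\in\cA^H$.
\item Each highest weight line in $\cP$ is defined by rational linear equations, since multiplicities are one. It thus contains a polynomial with coprime integer coefficients. So any $D\in\cA^H$ with integer coefficients acts on each $H$-irreducible summand by an integer.
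\end{itemize}
For such a $D$, the operator $D^\natural=\sum_{k\in K/H}kDk\inv\in\cA^K$ also has integer eigenvalues, because $K$ permutes the summands. These operators span $\cA^K$, so finitely many of them generate it. This proves (i).

The right $\cA^K$-module $(\cA\otimes W)^H\cong(\cA\otimes W\otimes\bC[K/H])^K$ is finitely generated. Choose generators $B_1,\dots,B_s$ with rational coefficients, scaled so that all $B_i^*B_j$ have integer coefficients. Fix $\mu$. By \eqref{eq_dense}, and since $\cA^K$ acts on $V_\mu$ by scalars, the map
$$
R:\bC^s\to\Hom_H(V_\mu,\cP\otimes W),\qquad Rc=\sum_jc_jB_j|_{V_\mu},
$$
is onto. Let $\Gamma_{ij}$ be the eigenvalue of $(B_i^*B_j)^\natural$ on $V_\mu$. It is an integer, and it is the value at $\eta_\mu$ of a fixed polynomial. For every unit vector $e\in V_\mu$,
$$
\sum_{i,j}\bar c_ic_j\Gamma_{ij}=\sum_{k\in K/H}\|(Rc)k\inv e\|^2\le\kappa\|Rc\|^2 .
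$$
So the matrix $\Gamma$ is positive semidefinite and has the same kernel as $R$. The product of its non-zero eigenvalues is, up to sign, a coefficient of its characteristic polynomial, hence at least $1$. Each non-zero eigenvalue is therefore at least $(1+\|\Gamma\|)^{-s}$.

Let $c=(c_{j\mu}(X))_j$ be the solution of $Rc=X$ orthogonal to $\ker R$. Then
$$
|c|^2\le\kappa(1+\|\Gamma\|)^s\|X\|^2 .
$$
If $X$ is $K$-equivariant, averaging the identity $Rc=X$ over $K$ replaces each $B_j$ by its mean $A_j$. This proves (ii).
\end{proof}

\subsection{A normal form for the bracket}

\begin{lemma}\label{lem_normal}
Assume that $K$ acts trivially on $\fz$. There is a product $h=\ell_1\cdots\ell_r$ of non-zero linear forms on $\fz$ with the following property. For each component $U$ of $\{h\ne0\}$ there are an orthogonal complex structure $J$ on $\fv$ and maps $g_\zeta\in{\rm GL}(\fv)$, all commuting with $K$, such that $g_\zeta$ and $g_\zeta\inv$ are tempered on $U$ and
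$$
\lan\zeta,[v,v']\ran=\lan Jg_\zeta v,g_\zeta v'\ran\qquad(\zeta\in U).
$$
\end{lemma}

\begin{proof}
Split $\fv=\fv_1\oplus\dots\oplus\fv_r$ orthogonally into irreducible real $K$-modules. Distinct summands commute, cf.\ \cite{V}. Indeed, if $\{X_a\}$ and $\{Y_b\}$ are orthonormal bases of two of them, the operators $\sum X_a^2$ and $\sum Y_b^2$ are $K$-invariant, so that
$$
0=\Big[\sum_aX_a^2,\sum_bY_b^2\Big]=4\la\Big(\sum_{a,b}[X_a,Y_b]X_aY_b\Big),
$$
and all $[X_a,Y_b]$ vanish. We can therefore work on one summand $\fv_i$.

Define the skew map $A_\zeta$ on $\fv_i$ by $\lan A_\zeta v,v'\ran=\lan\zeta,[v,v']\ran$. It commutes with $K$, and it is not zero for all $\zeta$, because $\fv_i$ is not central. Symmetric maps of $\fv_i$ commuting with $K$ are scalar. So $A_\zeta^2=-\nu(\zeta)^2$, where $\nu\ge0$ and $\nu^2$ is a non-zero quadratic form. Let $J_i$ be one of the $A_\zeta$ with $\nu(\zeta)=1$. In the same way,
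$$
A_\zeta J_i+J_iA_\zeta=-2\ell_i(\zeta),
$$
where $\ell_i$ is a non-zero linear form and $|\ell_i|\le\nu$.

On a given $U$ we may assume $\ell_i>0$, by changing the signs of $J_i$ and $\ell_i$. Put
$$
g_\zeta=\frac{A_\zeta+\nu J_i}{\sqrt{2(\nu+\ell_i)}}\qquad\text{on }\fv_i .
$$
This map is skew, and the two relations above give $g_\zeta^2=-\nu$ and $\nu J_ig_\zeta=g_\zeta A_\zeta$. Hence ${}^tg_\zeta J_ig_\zeta=A_\zeta$. Both $g_\zeta$ and $g_\zeta\inv=-g_\zeta/\nu$ are tempered, since $\nu\inv\le\ell_i\inv\le C|\zeta|^{r-1}|h|\inv$. We take $J=\bigoplus J_i$.
\end{proof}

\subsection{Proof of Proposition \ref{prop_trivial}}

If $\fv=\{0\}$, then $\cS_W=\cS(\fz)\otimes W^K$, and the statement holds with $r=0$ by Euclidean Fourier inversion. Otherwise take the $\ell_i$ of Lemma \ref{lem_normal}, and fix $G\in\cS_W$ and a component $U$. There are finitely many components. So it suffices to find $F_U\in\cE_W$ such that $\pi(F_U)=b(\zeta_\pi)\pi(G)$ if $\zeta_\pi\in U$, and $\pi(F_U)=0$ otherwise.

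The Bargmann--Fock construction \cite[Ch.~1]{Fo} for $(\fv,J)$ gives unitary operators $\omega(v)$ on the completion $\cF$ of $\cP$, with
$$
\omega(v)\omega(v')=e^{\frac i2\lan Jv,v'\ran}\omega(v+v'),\qquad k\,\omega(v)k\inv=\omega(kv).
$$
Symmetrised products of their infinitesimal generators define a $K$-equivariant linear bijection $d\omega:\fS(\fv)\to\cA$. By the Stone--von Neumann theorem, the only irreducible representation with central parameter $\zeta\in U$ is
$$
\pi_\zeta(v,z)=e^{i\lan\zeta,z\ran}\omega(g_\zeta v),\qquad\text{and}\qquad d\pi_\zeta(E)=d\omega\big(g_\zeta E(\zeta)\big).
$$
For $A\in(\cA\otimes W)^K$, expand $g_\zeta\inv d\omega\inv(A)$ in a homogeneous basis of $(\fS(\fv)\otimes W)^K$. This gives a finite sum
\begin{equation}\label{eq_A}
A=\sum_i\beta_i(\zeta)\,d\pi_\zeta(E_i),\qquad E_i\in\bD_W,\quad\beta_i\text{ tempered on }U .
\end{equation}
In particular $\cA^K$ is commutative, and Lemma \ref{lem_fock} applies. Conversely, for $D\in\bD(N)^K$ the operator $d\pi_\zeta(D)$ is a combination of fixed elements of $\cA^K$ with tempered coefficients.

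Choose $\cD$ beginning with the coordinates on $\fz$. Write $\xi=(\zeta,\xi'')$ and $\Omega=\{\xi:\zeta\in U\}$, and let $\xi(\zeta,\mu)$ be the joint eigenvalue of $d\pi_\zeta(\cD)$ on $V_\mu$. We have just seen that the $C_j$ and the $d\pi_\zeta(D_j)$ are polynomials in each other with tempered coefficients. Taking real parts, we obtain a tempered map $\Psi:\Omega\to\bR^p$ and a map $\Phi:U\times\bR^p\to\bR^d$, polynomial in the second variable with tempered coefficients, such that
\begin{equation}\label{eq_PhiPsi}
\Psi\big(\xi(\zeta,\mu)\big)=\eta_\mu,\qquad\Phi(\zeta,\eta_\mu)=\xi(\zeta,\mu).
\end{equation}

Consider $X_\mu(\zeta)=b(\zeta)\,\pi_\zeta(G)|_{V_\mu}$. It is a $K$-equivariant map into $\cF\otimes W$. Its range lies in $\cP\otimes W$, because $\cF$ is multiplicity free. We claim that, for all $\gamma$ and $n$,
\begin{equation}\label{eq_decay}
\|\de_\zeta^\gamma X_\mu(\zeta)\|\le C_{\gamma,n}\big(1+|\zeta|+|h(\zeta)|\inv+|\eta_\mu|\big)^{-n}.
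\end{equation}
Let $\widehat G$ be the Fourier transform in the $\fz$-variables. Then
$$
b(\zeta)\pi_\zeta(G)=\int_\fv\omega(v)\inv\otimes f_\zeta(v)\,dv,\qquad f_\zeta(v)=b(\zeta)\,|\det g_\zeta|\inv\,\widehat G(g_\zeta\inv v,\zeta).
$$
Each derivative of $b$ is $O(|h|^n)$ for all $n\ge0$. By Lemma \ref{lem_rapid}, $\zeta\mapsto f_\zeta$ is rapid with respect to every Schwartz norm in $v$. Composing the integral on the right with $C_j$ has the effect of applying to $f_\zeta$ a fixed differential operator in $v$ with polynomial coefficients. On $V_\mu$, it multiplies by the $j$-th coordinate of $\eta_\mu$. Repeating this proves \eqref{eq_decay}.

By Lemma \ref{lem_fock}(ii), the functions $u_{j\mu}(\zeta)=c_{j\mu}(X_\mu(\zeta))$ also satisfy \eqref{eq_decay}. Take $\psi\in C_c^\infty(\bR^p\times\bR^d)$, supported in the ball of radius $1/3$, with $\psi(0)=1$. On $\Omega$, set
$$
m_j(\xi)=\sum_\mu u_{j\mu}(\zeta)\,\psi\big(\Psi(\xi)-\eta_\mu,\ \xi-\Phi(\zeta,\eta_\mu)\big).
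$$
The $\eta_\mu$ are distinct lattice points, so locally at most one term is non-zero. On the support of the $\mu$-th term, $|\xi|\le1+|\Phi(\zeta,\eta_\mu)|$ is polynomially bounded in $|\zeta|$, $|h(\zeta)|\inv$ and $|\eta_\mu|$. Hence $m_j$ is rapid. By \eqref{eq_PhiPsi}, $m_j(\xi(\zeta,\mu))=u_{j\mu}(\zeta)$.

Finally write $A_j=\sum_i\beta_{ij}(\zeta)d\pi_\zeta(E_{ij})$ as in \eqref{eq_A}, and put $F_U=\sum_{i,j}E_{ij}\,T(\beta_{ij}m_j)$. This is an element of $\cE_W$. By \eqref{eq_pi}, $\pi(F_U)=0$ if $\zeta_\pi\notin U$, while for $\zeta\in U$ and every $\mu$,
$$
\pi_\zeta(F_U)|_{V_\mu}=\sum_ju_{j\mu}(\zeta)A_j|_{V_\mu}=b(\zeta)\,\pi_\zeta(G)|_{V_\mu}.
$$
This ends the proof.\qed

\section{The main theorem}\label{sec_main}

\begin{theorem}\label{thm_main}
Every nilpotent Gelfand pair has property (E), and therefore property (S).
\end{theorem}

\begin{proof}
We use induction on the triple formed by $\dim N$, $\dim K$ and the number of components of $K$, ordered lexicographically. Proper central reductions of $(N,K)$ precede it in this order. So do its quotient pairs, since $K_t\ne K$. We may thus assume that all of them have (E).

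If $\fz_0\ne\{0\}$, Proposition \ref{prop_central} with $\fs=\fz_0$ shows that any $F\in\cS_W$ is congruent modulo $\cE_W$ to some $M_{a(|\zeta_0|^2)}G$. This function is in $\cE_W$ by Proposition \ref{prop_quotient}.

If $\fz_0=\{0\}$, let $\ell_1,\dots,\ell_r$ be as in Proposition \ref{prop_trivial}. Each line $\fs=\fz\cap(\ker\ell_i)^\perp$ is $K$-invariant, and for it $|\sigma|^2$ is a positive multiple of $\ell_i^2$. Apply Proposition \ref{prop_central} to $F$ with the first line, then to the resulting $G$ with the second line, and so on. By \eqref{eq_stable}, $F$ is congruent modulo $\cE_W$ to some $M_bG$ with $b=\prod_ia_i(\ell_i^2)$. This function is in $\cE_W$ by Proposition \ref{prop_trivial}. When $r=0$ no inductive hypothesis is used, and this starts the induction.

That (E) implies (S) was shown in Section \ref{subsec_E}.
\end{proof}

In particular we recover Theorem 6.6 and Corollary 7.1 of \cite{FRY}.

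\begin{corollary}
A nilpotent Gelfand pair which satisfies hypothesis (H), and whose quotient pairs have property (S), has property (S). So do all the pairs in the six families of {\rm\cite[Table (1.1)]{FRY}}.
\end{corollary}

\end{document}
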